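\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{crl}[thm]{Corollary}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bH}{\mathbb H}
\newcommand{\bS}{\mathbb S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\bg}{\overline g}
\newcommand{\bd}{\overline d}
\newcommand{\wt}{\widetilde}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ricci}{Ricci}
\DeclareMathOperator{\tr}{tr}
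\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diver}{div}

\title[Tameness at the critical spectral constant]{Tameness of open $3$-manifolds with non negative Ricci curvature in the critical spectral sense}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complete orientable Riemannian $3$-manifold with finitely generated fundamental group is the interior of a compact manifold as soon as $\Delta+\frac12\Ric$ is non negative outside a compact set. If the manifold is open and the operator is non negative everywhere, the manifold is a handlebody or a line bundle over a closed surface. All these manifolds occur, and the classification fails for every constant smaller than $\frac12$.
\end{abstract}
\maketitle

\section{Introduction}

By a theorem of Huber, a complete surface with integrable Gaussian curvature has finite topology. Fischer-Colbrie \cite{FC} and Castillon \cite{Cas} found that spectral assumptions also control the topology. For instance, a complete open Riemann surface on which $\Delta+\lambda K\ge0$ for some $\lambda>1/4$ is a plane or a cylinder. The threshold $1/4$ is the value at which the hyperbolic plane appears. Hyperbolic $3$-space appears at the value $1/2$, and the subject of this paper is the topology of open $3$-manifolds at this critical value.

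Manifolds are connected, $\Delta=-\diver\nabla$, and $\Ric(x)$ denotes the smallest eigenvalue of the tensor $\Ricci$ at $x$. We put
$$L=\Delta+\tfrac12\Ric ,$$
and say that $L$ is non negative on an open set $O$ when $\int |d\varphi|^2+\frac12\Ric\varphi^2\ge0$ for all $\varphi\in C_c^\infty(O)$. This holds in particular if $\Delta+\lambda\Ric$ or $\Delta-\lambda\Ric_-$ is non negative on $O$ for some $\lambda\ge1/2$. A manifold is \emph{tame} if it is diffeomorphic to the interior of a compact manifold. Our main result is:

\begin{thm}\label{A}
Let $(M^3,g)$ be a complete orientable Riemannian manifold with finitely generated fundamental group. If $L$ is non negative outside a compact set, then $M$ is tame.
\end{thm}

The hypothesis is satisfied when $L$ has finite Morse index \cite{FC}. No pointwise or integral curvature bound, Sobolev inequality or volume condition is assumed. When $L$ is non negative everywhere we obtain a classification.

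\begin{thm}\label{B}
Let $(M^3,g)$ be complete, open and orientable, with $L\ge0$. Then one of the following holds.
\begin{enumerate}[i)]
\item $M$ is a line bundle over a closed surface, and $M$ or a double cover of $M$ is isometric to a warped product $(\R\times\Sigma,dt^2+f(t)^2g_\Sigma)$ with $\Sigma$ closed.
\item Every covering of $M$ with finitely generated fundamental group is the interior of a handlebody. In particular $\pi_1(M)$ is locally free and the universal cover of $M$ is diffeomorphic to $\R^3$.
\end{enumerate}
\end{thm}

\begin{crl}\label{C}
An open orientable $3$-manifold with finitely generated fundamental group has a complete metric with $L\ge0$ if and only if it is a line bundle over a closed or open surface. The only contractible such manifold is $\R^3$.
\end{crl}

If $\Ricci\ge-2g$, the bottom $\lambda_0$ of the spectrum of $\Delta$ is at most $1$ \cite{Che}. Li and Wang \cite{LW} described the case of equality when there are at least two ends. Our results also cover the one-ended case.

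\begin{crl}\label{D}
Let $(M^3,g)$ be complete and orientable, with $\Ricci\ge-2g$ and finitely generated fundamental group. If the spectrum below $1$ consists of finitely many eigenvalues of finite multiplicity, then $M$ is tame. If $\lambda_0=1$, then $M$ is the interior of a handlebody or a line bundle over a closed surface, and each of these manifolds occurs.
\end{crl}

The constant $1/2$ in Theorem \ref{B} is optimal. By Canary, Minsky and Taylor \cite{CMT}, the interior of a book of $I$-bundles with three pages has complete hyperbolic metrics with $\lambda_0$ arbitrarily close to $1$. It therefore carries metrics with $\Delta+\lambda\Ric\ge0$ for each $\lambda<1/2$. Finite generation cannot be removed from Theorem \ref{A}, as one sees from $dt^2+\cosh^2t\;g_\Sigma$ with $\Sigma$ a hyperbolic surface of infinite type.

Here is the earlier work closest to these statements.
\begin{itemize}
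\item Open $3$-manifolds with $\Ricci\ge0$ were classified by Schoen--Yau \cite{SY} and Liu \cite{Liu}. Closed $3$-manifolds with $L\ge0$ were classified by Bour and Carron \cite{BC}; Corollary \ref{C} is the open counterpart of their theorem.
\item Our starting point is Carron's paper \cite{Car}. He obtains $M\simeq\R^3$ from a Sobolev inequality together with $\Delta-\lambda\Ric_-\ge0$, assuming either $\lambda>2$ and $\Ric_-\in L^{3/2}$, or $\lambda>1$ and $\Ricci\in L^{3/2}$.
\item Manifolds with two ends split as products when $\lambda>1/2$ \cite{APX,CMMR}. At $\lambda=1/2$ they split as warped products, by recent theorems of Sun--Wang--Zhu \cite{SWZ} and Mannella--Pozzetta \cite{MP}. The latter paper also shows that $H_2(M)=0$ apart from warped products and their quotients.
\item A contractible complete $3$-manifold with non negative scalar curvature is $\R^3$ \cite{YZ}. That theory does not apply here, since our class contains hyperbolic handlebodies of every genus.
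\end{itemize}

Our proof does not estimate the genus of minimal surfaces or level sets. It has three stages.
\begin{enumerate}[i)]
\item If $Lu\ge 0$, we study the geodesics of the possibly incomplete metric $u^4g$. This time change is used in \cite{CMR,Car}, and the corresponding comparison geometry appears in \cite{Wyl,HW,SWZ}. Combining it with Gromov's short basis argument \cite{Gro78}, in the spirit of \cite{Cai,Sor}, we bound the number of generators of the fundamental group of an end relative to infinity.
\item We bound the total volume of the hyperbolic pieces (the ``guts'' of \cite{AST}) that an end can contain. As in Gromov's smoothing technique \cite{Gro82}, a bounded cocycle is evaluated on a family of probability measures; ours are harmonic measures, and our cocycle uses truncated simplices as in \cite{FM}. The main new ingredient is a Hardy type inequality, Proposition \ref{hardy}. It says that the defect in Yau's refined Kato inequality controls the Jacobian of the harmonic measure.
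\item We show that these two bounds force tameness. The compression procedure used at this stage comes from the end reductions of Brin and Thickstun \cite{BT}.
\end{enumerate}

Sections \ref{sec2}, \ref{sec3} and \ref{sec4} carry out these stages in turn. The theorems are deduced in Section \ref{sec5}, and two auxiliary facts are proved in an appendix.

\section{Geodesics after time change}\label{sec2}

In Sections \ref{sec2} and \ref{sec3}, $(M^3,g)$ is complete and orientable, $X$ is the closure of an unbounded component of the complement of a smooth compact domain, and $L\ge0$ on a neighborhood of $X$. Let $\Gamma=\pi_1(X)$ and let $\wt X$ be the universal cover. Functions are lifted to $\wt X$ without change of notation.

A \emph{domain of $X$} is a smooth compact connected neighborhood $\Omega$ of $\partial X$ in $X$. We write $\partial_+\Omega=\partial\Omega\setminus\partial X$, and $\wt\Omega$ for the preimage of $\Omega$ in $\wt X$. We fix an exhaustion $(\Omega_j)$ of $X$ by domains.

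A \emph{gauge} is a positive function $u\in C^{2,\alpha}_{loc}(X)$ with $Lu\ge0$; see Proposition \ref{gauges} for existence. It defines the metric $\bg=u^4g$, the length $\cL(c)=\int_cu^2\,ds_g$, and the associated length distance $\bd$ on $X$ or $\wt X$. All differential operators, norms and volume integrals refer to $g$.

\subsection{The second variation}

\begin{lemm}\label{second}
Let $c\colon[0,\ell]\to\operatorname{int}\wt X$, $\ell>0$, be parametrized by $g$-arclength, and let $h_0,h_1$ be $C^2$ functions near its endpoints. Assume that $c$ minimizes $\cL(c)+h_0(c(0))+h_1(c(\ell))$ among nearby paths. Then for every Lipschitz function $\psi$,
$$\Big(\psi^2\frac{\Delta h_0}{u^2}\Big)(0)+\Big(\psi^2\frac{\Delta h_1}{u^2}\Big)(\ell)\le2\int_0^\ell\Big(\psi'^2-\frac{Lu}{u}\psi^2\Big)dt.$$
If an endpoint is kept fixed, the same holds for those $\psi$ which vanish at this endpoint.
\end{lemm}

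\begin{proof}
Put $U=u^2$ and $T=c'$. The first variation gives $\nabla_TT=\nabla^\perp U/U$ along $c$, with $\nabla h_0=UT$ and $\nabla h_1=-UT$ at the respective endpoints. Let $E_1,E_2$ be an orthonormal normal frame, parallel for the normal connection, and let $\varphi=\psi/u$. The sum of the second derivatives of $\cL(\exp(s\varphi E_i))$ at $s=0$ is
$$I=\int_0^\ell 2U\varphi'^2+\varphi^2\Big(\tr_\perp\nabla^2U-U\Ricci(T,T)-2\frac{|\nabla^\perp U|^2}{U}\Big)\,dt.$$
Since $\tr_\perp\nabla^2U=-\Delta U-U''+|\nabla^\perp U|^2/U$, the bracket equals
$$-2u\big(\Delta u+\tfrac12\Ricci(T,T)u\big)-2|\nabla^\perp u|^2-2uu''\le-2uLu-2uu''.$$
Therefore
$$I\le2\int_0^\ell\Big(\psi'^2-\frac{Lu}u\psi^2\Big)dt-2\Big[\psi^2\frac{u'}u\Big]_0^\ell .$$
Minimality gives $0\le I+\varphi(0)^2\tr_\perp\nabla^2h_0+\varphi(\ell)^2\tr_\perp\nabla^2h_1$. Sliding the endpoints along the $\bg$-geodesic that extends $c$ gives $\nabla^2h_0(T,T)\ge U'(0)$ and $\nabla^2h_1(T,T)\ge-U'(\ell)$. When these inequalities are combined, the terms in $u'$ cancel.
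\end{proof}

\begin{coro}\label{super}
Let $b\colon X\to\R$ be $1$-Lipschitz for $\bd$, and let $O\subset\operatorname{int}X$ be open. Suppose that each point of $O$ is the origin of paths $c$ in $\operatorname{int}X$, of arbitrarily large $g$-length, along which $b$ decreases by $\cL(c)$. Then $b$ is superharmonic in $O$.
\end{coro}

\begin{proof}
Let a smooth function $\phi$ touch $b$ from below at $x\in O$. Such a path from $x$, of $g$-length $\ell$, minimizes $\cL(c)-\phi(c(0))$ with its other end fixed. Lemma \ref{second} with $\psi=1-t/\ell$ gives $\Delta\phi(x)\ge-2u^2(x)/\ell$. Hence $\Delta b\ge0$ in the viscosity sense.
\end{proof}

\subsection{Short generators relative to infinity}

\begin{prop}\label{rank}
There is an integer $r=r(X)$ with the following properties. The manifold $X$ has at most $r+1$ ends. If $W$ is a domain of $X$ and $X\setminus W$ is connected, then $\Gamma$ is generated by the image of $\pi_1(X\setminus W)$ and $r$ further elements.
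\end{prop}

\begin{proof}
We use a gauge with $Lu>0$. Let $\rho=\bd(\cdot,\partial X)$ and $Z_j=\overline{X\setminus\Omega_j}$. A path from $m$ to $Z_j$ is called a \emph{$j$-exit} if it minimizes $\cL(c)-\rho(\text{end of }c)$ among all paths from $m$ to $Z_j$.

\smallskip
\emph{Step 1. There is a compact set $A$ such that, for large $j$, every $j$-exit meeting $\partial X$ starts in $A$.}
Suppose that $x$ precedes a point $p\in\partial X$ on a $j$-exit. The part of the path after $p$ has length at least the value of $\rho$ at its end. So minimality gives
\begin{equation}\label{exit}
\bd(x,z)-\rho(z)\ge\bd(x,p)\qquad\text{for all }z\in Z_j .
\end{equation}
If the claim fails, there are $j$-exits, with $j\to\infty$, which start at points $m_j\to\infty$ and pass through points $p_j\in\partial X$. Let $\gamma_j$ be the reversed segment from $p_j$ to $m_j$. Since $g$ is complete, a subsequence converges to a $\bd$-minimizing path $\gamma$ of infinite $g$-length. Such a path is unbounded.

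Parametrize these paths by $\bg$-arclength, so that $\gamma$ is defined on $[0,s_*)$ with $0<s_*\le\infty$. Let $D$ be the $\bd$-diameter of $\partial X$. Fix $t<s_*$ and choose $s_j>t$ with $\gamma(s_j)\in Z_j$. By \eqref{exit},
$$t\le\bd(\gamma_j(t),\gamma(s_j))-\rho(\gamma(s_j))\le o(1)+s_j-t-\max(0,s_j-D).$$
Thus $2t\le\min(s_*,D)$ for every $t<s_*$, which is absurd.

\smallskip
\emph{Step 2. Choice of generators.}
Let $W$ be a domain of $X$ whose complement has no bounded component. Let $E$ be the set of components of $\wt X\setminus\wt W$. Fix a large $j$. For a path $c$ in $\wt X$ whose ends $z,z'$ lie over $Z_j$, put
$$\cR(c)=\cL(c)-\rho(z)-\rho(z').$$
As $\rho$ is $1$-Lipschitz, passing to a subpath does not increase $\cR$.

We define $\Gamma$-invariant equivalence relations $\sim_i$ on $E$, starting with equality for $i=0$. Suppose $\sim_{i-1}$ has more than one class. Among the paths as above whose ends lie in inequivalent elements of $E$, let $c_i$ minimize $\cR$. A minimizer exists: each competitor contains a competitor lying in $\wt\Omega_j$, on which $\Gamma$ acts cocompactly. Let $\sim_i$ be the invariant relation generated by $\sim_{i-1}$ and the pair joined by $c_i$. The sequence $\cR(c_i)$ is non decreasing.

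The path $c_i$ meets $\wt W$ and minimizes $\cL$ between its ends. It must meet $\partial\wt X$. Otherwise we apply Lemma \ref{second} with $\psi=(1-|t|/R)_+$, where $t$ is measured from a point of $\wt W$ and $R=d_g(W,Z_j)$, and find $\int\psi^2Lu/u\le2/R$. For large $j$ this is false, because the left side has a positive lower bound depending only on $W$ and $u$.

Since $|\rho(z)-\rho(z')|\le\cL(c_i)$, some point $m_i$ divides $c_i$ into two halves on each of which $\cL-\rho(\text{end})$ equals $\cR(c_i)/2$. Both halves project to $j$-exits. Indeed, a better path from $m_i$ would end in an element of $E$ inequivalent to one of the two ends of $c_i$, and would yield a better competitor. By Step 1, $m_i$ lies over $A$. After a translation, it lies in a compact set $A'\subset\wt X$ independent of $W$ and $j$.

\smallskip
\emph{Step 3. Packing.}
Fix $r_0>0$ such that the closed $r_0$-neighborhood $A''$ of $A'$ for $\bd$ is compact. We may assume $A''\subset\operatorname{int}\wt\Omega_j$. Let $p_i^\pm\in A''$ be the two points of $c_i$ at distance $r_0$ from $m_i$.

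Suppose that $i<k$ and $\bd(p_i^\pm,p_k^\pm)<2r_0$ for both signs. Then the $+$ ends of $c_i$ and $c_k$ are joined by a path with
$$\cR<\tfrac12\cR(c_i)+\tfrac12\cR(c_k)\le\cR(c_k),$$
so they are equivalent for $\sim_{k-1}$. The same is true of the $-$ ends. The two ends of $c_i$ are also equivalent, hence so are the two ends of $c_k$, a contradiction.

The process therefore stops after at most $r$ steps, where $r$ is a packing number of $A''\times A''$. Thus $r$ orbits of pairs connect $E$, and $E/\Gamma$ has at most $r+1$ elements. If $X\setminus W$ is connected, then $E=\Gamma/B$, where $B$ is the image of its fundamental group. Writing the pairs as $(B,\tau_iB)$, we get $\Gamma=\la B,\tau_1,\dots,\tau_r\ra$.
\end{proof}

\section{A bound for the hyperbolic pieces of an end}\label{sec3}

We use the following form of the Jaco--Shalen--Johannson decomposition and of Thurston's hyperbolization theorem; see \cite[Sections 3 and 4]{Bon}. Let $P$ be a compact orientable irreducible $3$-manifold with non empty incompressible boundary containing no sphere. Finitely many disjoint essential annuli and incompressible tori cut $P$ into pieces of three kinds:
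\begin{itemize}
\item \emph{pages}: $I$-bundles over surfaces with $\chi<0$, which meet $\partial P$ in the $\partial I$-bundle;
\item \emph{Seifert pieces}, whose frontier and whose intersection with $\partial P$ are unions of fibers;
\item \emph{hyperbolic pieces} $Q$: once the frontier and the torus components of $\partial Q$ are removed, $Q$ has a complete hyperbolic metric of finite volume with totally geodesic, possibly empty, boundary. The removed surfaces correspond to the cusps.
\end{itemize}
Here the frontier of a piece is the union of the cutting surfaces it contains. By inserting solid tori and merging Seifert pieces, we arrange that each cutting annulus has a Seifert piece on exactly one side. The goal of this section is:

\begin{theo}\label{volume}
There is a number $n(X)$ with the following property. Let $P_1,\dots,P_k\subset\operatorname{int}X$ be compact irreducible $3$-dimensional submanifolds with disjoint interiors, whose boundary components have positive genus and are $\pi_1$-injective in $X$. Then their decompositions contain altogether at most $n(X)$ hyperbolic pieces.
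\end{theo}

\subsection{The harmonic measure}
Fix a domain $W$ of $X$. Let $\cE$ be the set of components of the preimage in $\wt X$ of $\partial X\cup\overline{X\setminus W}$. For large $j$, each boundary component of $\wt\Omega_j$ lies in a unique $e\in\cE$. Let $f_e$ be the harmonic measure of $e\cap\partial\wt\Omega_j$ in $\wt\Omega_j$.

Since $\Omega_j$ is compact, Brownian motion reaches $\partial\wt\Omega_j$ almost surely. So the maximum principle holds for bounded harmonic functions, and
$$\sum_ef_e=1,\qquad f_{\tau e}\circ\tau=f_e\quad(\tau\in\Gamma).$$
Let $\cF$ be the family of the partial sums $\sum_{e\in\cE'}f_e$, for $\cE'\subset\cE$. Its members are harmonic, take values in $[0,1]$ and are locally constant on the boundary. Elliptic estimates bound their derivatives on compact sets. By choosing $\cE'$ according to signs, we obtain local bounds for $\sum_e|\nabla^mf_e|$ for every $m$. The Sobolev embedding then shows that $\sum_ef_e$ converges absolutely in $C^m_{loc}$. On a given compact set, these bounds are independent of $W$ and of large $j$.

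We set
$$a_e=|df_e|,\qquad a=\sum_ea_e .$$
The function $a$ is $\Gamma$-invariant, so it descends to $\Omega_j$.

\subsection{A gradient estimate}
A related estimate for Green functions is proved in \cite{CCMMR} in the range $\lambda>2/3$. At the critical constant we use a two point maximum principle, a method for which we refer to \cite{AC}.

\begin{prop}\label{gradient}
For each gauge $u$ there is a constant $C(W,u)$ such that, on any given compact subset of $X$, one has $a\le C(W,u)\,u^2$ for all large $j$.
\end{prop}

\begin{proof}
Let $k_j$ be harmonic in $\Omega_j$, equal to $1$ on $\partial X$, and equal to $0$ on and beyond $\partial_+\Omega_j$. Let $k=\lim k_j>0$. Put $\beta=\lim_j\bd(\cdot,X\setminus\Omega_j)\in(0,\infty]$; this limit is monotone.

If $\beta$ is finite, it is $1$-Lipschitz. For $x\in\Omega_j$, the value $\beta(x)$ is then the minimum of $\cL(c)+\beta(\text{end of }c)$ over the paths in $\Omega_j$ from $x$ to $\partial_+\Omega_j$. Let $m=\min_{\partial X}\beta$. When $\beta(x)<m$, the minimizing paths avoid $\partial X$. By Corollary \ref{super}, $\min(1,\beta/m)$ is superharmonic, and so $k\le\beta/m$.

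Put $\kappa=1/\min_Wk$. Whether $\beta$ is finite or not, we can choose $\Lambda$ with $\kappa k<\Lambda\beta$ on $X$. We also take $\Lambda$ so large that $|dF|\le\Lambda u^2$, for all $F\in\cF$ and all large $j$, at the points within $\bd$-distance $1/\Lambda$ of $\partial\wt X$.

Fix $N$ with $W\subset\Omega_N$ and let $h=\kappa(k-k_N)\ge0$. By compactness, for large $j$ we have $\kappa k\le\Lambda\bd(\cdot,\partial_+\Omega_j)$ on $\Omega_N$. Outside $\Omega_N$ we have $\kappa k=h$. It follows that, for $F\in\cF$ and a path $c$ in $\wt\Omega_j$ from $x$ to a point $z$ over $\partial_+\Omega_j$,
\begin{equation}\label{bdry}
|F(x)-F(z)|\le\Lambda\cL(c)+h(x).
\end{equation}
Indeed, if $c$ meets $\wt W$, then $\Lambda\cL(c)\ge\min_W\kappa k=1$. Otherwise $c$ lies in a single $e\in\cE$, where $|F-F(z)|\le\kappa k$ by the maximum principle.

We claim that for every $F\in\cF$ and every path $c$ in $\wt\Omega_j$ from $x$ to $y$,
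\begin{equation}\label{twopoint}
F(x)-F(y)\le\Lambda\cL(c)+h(x)+h(y).
\end{equation}
Suppose not, and take a smooth $q\le0$ on $\Omega_j$ with $\Delta q=-1$. For small $\ve>0$, the supremum over $(F,c)$ of
$$F(x)-F(y)-\Lambda\cL(c)-(h-\ve q)(x)-(h-\ve q)(y)$$
is positive. It is attained, because $\Gamma$ acts cocompactly on $\wt\Omega_j$, the family $\cF$ is invariant and compact for local uniform convergence, and only paths with $\cL\le1/\Lambda$ matter. A maximizing path is not constant. It avoids $\partial\wt\Omega_j$, by \eqref{bdry} and the choice of $\Lambda$.

Apply Lemma \ref{second} with $\psi=1$ and
$$\Lambda h_0=-F+h-\ve q,\qquad\Lambda h_1=F+h-\ve q.$$
If an endpoint lies over $\partial_+\Omega_N$, we replace $h$ near it by the harmonic function $\kappa k$, which touches $h$ from above. Since $\Delta h_i=\ve/\Lambda>0$, we get a contradiction. This proves \eqref{twopoint}.

As $N\to\infty$, $h$ tends to zero locally uniformly, while the Hessians of the $F\in\cF$ are locally uniformly bounded. Hence \eqref{twopoint} gives $|dF|\le2\Lambda u^2$ over any given compact set, for large $j$. Finally, $a\le6\sup_{F\in\cF}|dF|$ pointwise.
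\end{proof}

\subsection{A Hardy type inequality}
Each $f_e$ is non constant, so $a_e>0$ almost everywhere. Put
$$p_e=\frac{a_e}a,\qquad n_e=\frac{\nabla f_e}{a_e},\qquad s_{ee'}=|n_e\wedge n_{e'}|,\qquad\sigma^2=\sum_{e,e'}p_ep_{e'}s_{ee'}^2\le1 .$$
The function $\sigma$ measures how far the map $(f_e)$ is from having rank one. By the Cauchy--Schwarz inequality and $|n_e\wedge n_{e'}\wedge n_{e''}|\le s_{ee'}s_{ee''}$,
\begin{equation}\label{wedge}
\sum|df_e\wedge df_{e'}|\le a^2\sigma,\qquad\sum|df_e\wedge df_{e'}\wedge df_{e''}|\le a^3\sigma^2 .
\end{equation}

\begin{prop}\label{hardy}
There is a universal constant $C$ such that, for every Lipschitz function $\chi$ with compact support in the interior of $\Omega_j$,
$$\int\chi^2a^3\sigma^2\le C\int a\,|d\chi|^2 .$$
\end{prop}

\begin{proof}
\emph{Step 1. The Kato defect.} With $n=n_e$, write
$$a_e^{-1}\nabla^2f_e=\mu\,n\otimes n-\tfrac\mu2(g-n\otimes n)+\tau\otimes n+n\otimes\tau+B,$$
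where $\tau\perp n$ and $B$ is a trace free symmetric tensor on $n^\perp$. Let $\delta_e^2=\frac12|\tau|^2+|B|^2$. Then
\begin{equation}\label{dn}
\nabla\log a_e=\mu n+\tau,\qquad\nabla_Vn=-\tfrac\mu2V^\perp+BV^\perp+\la V,n\ra\tau .
\end{equation}
Where $a_e>0$, the Bochner formula reads
\begin{equation}\label{bochner}
-\Delta a_e=a_e\Ricci(n,n)+a_e\delta_e^2+\frac{|da_e|^2}{2a_e}.
\end{equation}
Approximating $a_e$ by $\sqrt{a_e^2+\ve}$ and using Fatou's lemma, we see that the inequality $\ge$ holds in the sense of distributions. Put
$$\theta_e^2=\delta_e^2+\tfrac12|d\log p_e|^2,\qquad\theta^2=\sum_ep_e\theta_e^2 .$$
Since $\sum dp_e=0$, we have $\sum|da_e|^2/a_e=|da|^2/a+a\sum p_e|d\log p_e|^2$. Summation over $e$ therefore gives, on $\Omega_j$,
$$-\Delta a\ge\Ric a+a\theta^2+\frac{|da|^2}{2a}.$$
In particular $\sqrt a\in H^1_{loc}$. We test with $\chi^2$ and use $L\ge0$:
\begin{equation}\label{defect}
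\int\chi^2a\theta^2\le2\int a|d\chi|^2-2\int\Big(|d(\chi\sqrt a)|^2+\tfrac12\Ric\chi^2a\Big)\le2\int a|d\chi|^2 .
\end{equation}

\emph{Step 2. Pointwise estimates.} Let $\xi=\nabla\log a=\nabla\log a_e-\nabla\log p_e$. From \eqref{dn} we get
$$|\xi\wedge n_e|\le C\theta_e,\qquad\nabla_Vn_e=-\tfrac12\la\xi,n_e\ra V^\perp+O(\theta_e|V|),$$
with an error orthogonal to $n_e$. The sine of the angle between two lines satisfies the triangle inequality, so
\begin{equation}\label{xi}
|\xi|s_{ee'}\le C(\theta_e+\theta_{e'}),\qquad|\xi|\sigma\le C\theta .
\end{equation}
Write $n,n',s$ for $n_e,n_{e'},s_{ee'}$, and let $t=\la n,n'\ra$. Then
$$\nabla t=-\tfrac12\big(\la\xi,n\ra(n'-tn)+\la\xi,n'\ra(n-tn')\big)+O\big((\theta_e+\theta_{e'})s\big).$$
The first term is $O(|\xi|s^2)$. To see this, we may change the sign of $n'$ so that $t\ge0$. Then $|n-n'|\le2s$, $|n-tn'|=s$, and $(n'-tn)+(n-tn')=(1-t)(n+n')=O(s^2)$.

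Using \eqref{xi}, we obtain $|\nabla s^2|\le C(\theta_e+\theta_{e'})s$. Together with $|\nabla p_e|\le2p_e\theta_e$ and the Cauchy--Schwarz inequality, this gives $|\nabla\sigma^2|\le C\sigma\theta$. By \eqref{xi} again,
\begin{equation}\label{dN}
|\nabla(a^2\sigma^2)|\le Ca^2\sigma\theta .
\end{equation}

\emph{Step 3. Integration by parts.} Consider the invariant vector field
$$Y=a^2\sigma^2\sum_ew_en_e,\qquad w_e=\frac{f_ep_e}{f_e+p_e}\le p_e .$$
It is locally Lipschitz. Indeed, $a^2\sigma^2=a^2-|\sum df_e\otimes df_e/a_e|^2$ is locally Lipschitz and at most $a^2$. The other factor equals $\sum f_e\nabla f_e/(af_e+a_e)$; it is bounded by $1$, and its derivative is locally $O(1/a)$.

We have $\partial w_e/\partial f_e=p_e^2/(f_e+p_e)^2$ and $0\le\partial w_e/\partial p_e\le1$. Since $\sum p_e=\sum f_e=1$, H\"older's inequality gives $\sum p_e^3/(f_e+p_e)^2\ge1/4$. Hence
$$\diver\sum_ew_en_e\ge\frac a4-\sum_e\big(|\nabla p_e|+p_e|\diver n_e|\big)\ge\frac a4-C(\theta+|\xi|).$$
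With \eqref{xi} and \eqref{dN}, we find
$$\diver Y\ge\tfrac14a^3\sigma^2-Ca^2\sigma\theta,\qquad|Y|\le a^2\sigma .$$
Multiplying by $\chi^2$ and integrating,
$$\int\chi^2a^3\sigma^2\le C\Big(\int\chi^2a^3\sigma^2\Big)^{1/2}\Big(\int\chi^2a\theta^2+a|d\chi|^2\Big)^{1/2}.$$
The conclusion follows from \eqref{defect}.
\end{proof}

\subsection{A bounded cocycle}
Let $P_1,\dots,P_k$ be as in Theorem \ref{volume}, and let $Q$ be a hyperbolic piece of $P=P_i$. Either $Q$ or its double is a complete hyperbolic manifold of finite volume. By the Margulis lemma, we can therefore choose a compact set $Q_0\subset\operatorname{int}Q$ whose hyperbolic volume is at least a universal constant $v_0>0$.

Let $\wt Q\subset\wt P$ be components of the preimages of $Q$ and $P$ in $\wt X$; they are universal covers. The hyperbolic part of $\wt Q$ is a convex set $\cC\subset\bH^3\subset\R^{3,1}$ bounded by disjoint planes. To each boundary plane we associate its unit normal $v$, with $\la v,\cdot\ra\le0$ on $\cC$. To each cusp we associate, equivariantly, a future null vector $\nu$. A lift of a frontier annulus is adjacent to two planes which are tangent at its cusp, so the corresponding vectors $v,v',\nu$ span a space of dimension two.

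The two edges of a lifted essential annulus lie in different components of $\partial\wt P$, and each frontier component of $\wt Q$ separates $\wt P$. Hence a component $\wt S$ of $\partial\wt P$ contains at most one boundary plane of $\cC$. We \emph{label} $\wt S$ by the normal of this plane if there is one. Otherwise, $\wt S$ either covers a torus cusp of $Q$ or lies behind a single frontier component of $\wt Q$, and we label it by the corresponding null vector. We then label all points of $\wt X$, relative to $\wt Q$:
\begin{itemize}
\item a point of $\operatorname{int}\wt Q$ gets its position vector in $\bH^3$;
\item another point of $\operatorname{int}\wt P$ gets the null vector of the frontier component on or behind which it lies;
\item a point on or behind a component $\wt S$ of $\partial\wt P$ gets the label of $\wt S$.
\end{itemize}
For $o\in\operatorname{int}\cC$, all labels lie in the half space $\la\cdot,o\ra<0$. The rays of this half space form an affine space containing the Klein model. Four labels thus span an oriented affine simplex, independent of $o$. We define $c_{\wt Q}(x_0,\dots,x_3)$ to be the signed hyperbolic volume of the part of this simplex that lies over $Q_0$. Finally, let
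$$c=\sum_{\wt Q}c_{\wt Q},$$
where the sum runs over all lifts of all hyperbolic pieces.

\begin{lemm}\label{cocycle}
The function $c$ is a $\Gamma$-invariant alternating cocycle on $\wt X^4$, bounded by a universal constant.
\end{lemm}

\begin{proof}
Let $y_0,\dots,y_3$ be labels. The part of their simplex inside $\cC$ is contained in the polytope of points $y=\sum t_iy_i$, $t_i\ge0$, such that $\la y,y_i\ra\le0$ for all $i$. On this polytope $\la y,y\ra\le0$, so it lies in the closed Klein ball. It has at most eight faces, and hyperbolic tetrahedra have bounded volume. Thus $c_{\wt Q}$ is universally bounded. It is a cocycle because the boundary of an affine $4$-simplex in $\R^3$ has degree zero almost everywhere.

It remains to check that at most one term of the sum is non zero. Suppose that the labels of $x_0,\dots,x_3$ relative to $\wt Q$ are linearly independent, and let $\wt Q'\subset\wt P'$ be another lifted piece.

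If $\wt P'\ne\wt P$, at most one $x_i$ lies on or behind the component of $\partial\wt P$ facing $\wt P'$. The other three have the same label relative to $\wt Q'$.

If $\wt P'=\wt P$, let $\alpha$ be the frontier component of $\wt Q$ facing $\wt Q'$. Put $\Sigma_i=\{x_i\}$ if $x_i\in\operatorname{int}\wt P$; otherwise let $\Sigma_i$ be the component of $\partial\wt P$ on or behind which $x_i$ lies. If $\Sigma_i$ meets the closed side of $\alpha$ containing $\wt Q'$, its label relative to $\wt Q$ is one of the vectors $v,v',\nu$ attached to $\alpha$. This happens for at most two indices. Two of the $\Sigma_i$ therefore lie on the other side of $\alpha$, and they have the same label relative to $\wt Q'$.

In both cases $c_{\wt Q'}(x_0,\dots,x_3)=0$.
\end{proof}

Choose $W$ containing all the $P_i$ in its interior. Labels are constant on each $e\in\cE$, so $c$ defines a cocycle on $\cE^4$. The form
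$$\omega=\sum c(e_0,e_1,e_2,e_3)\,f_{e_0}\,df_{e_1}\wedge df_{e_2}\wedge df_{e_3}$$
is invariant and descends to $\Omega_j$.

\begin{lemm}\label{degree}
We have $\int_{\Omega_j}\omega=\sum_Q\vol(Q_0)$.
\end{lemm}

\begin{proof}
The form $\omega$ is the pull back, by $(f_e)$, of a form on the simplex of probability measures on $\cE$. This form is closed by the cocycle identity. By Stokes' formula applied to a linear homotopy, the integral is unchanged if $(f_e)$ is replaced by an equivariant piecewise affine map with the same boundary values.

Take a fine triangulation of $\Omega_j$ for which the pieces are subcomplexes. Assign equivariantly an element $e(x)\in\cE$ to each lifted vertex $x$, with $x\in e(x)$ on the boundary, and extend affinely. The integral becomes the sum of $c(e(x_0),\dots,e(x_3))$ over the oriented simplices of $\Omega_j$. By the cocycle identity, this sum does not change when the value assigned to an orbit of interior vertices is changed. It therefore equals $\sum c(x_0,\dots,x_3)$.

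A simplex outside $\wt Q$ has at most three distinct labels relative to $\wt Q$. So the contribution of $Q$ is the signed volume, over $Q_0$, of the straightened triangulation of $Q$.

Consider a small simplex of $\wt Q$ close to $\partial\wt Q$. Its labels consist of at most one normal $v$ and of points of a convex set. This set is the intersection of $\cC$ with either a thin neighborhood of a boundary plane or a deep horoball (to which we add its center). If $v$ occurs, its plane is uniformly close to all the finite points of this set. Adding a positive multiple of $v$ to a point moves it along the perpendicular towards the plane, and then out of $\cC$. Hence the straightened simplex meets $\cC$ only near a boundary plane or deep in a cusp, and it misses the preimage of $Q_0$.

On the remaining simplices, straightening is uniformly close to the identity. So the straightened triangulation has degree one over $Q_0$.
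\end{proof}

\subsection{Proof of Theorem \ref{volume}}
On each $e\in\cE$ lying over $\overline{X\setminus W}$, put
$$\eta=\sum c(e,e_0,e_1,e_2)\,f_{e_0}\,df_{e_1}\wedge df_{e_2}.$$
This defines a form on $\Omega_j\setminus W$ whose restriction to $\partial_+\Omega_j$ vanishes. The cocycle identity and $\sum f_e=1$ give $d\eta=\omega$. By \eqref{wedge} and Lemma \ref{cocycle}, $|\omega|\le Ca^3\sigma^2$ and $|\eta|\le Ca^2\sigma$.

Fix a cut off function $\chi_0$, independent of $W$, which vanishes near $\partial X$ and equals $1$ outside a collar. On this collar $a\le C(X)$. Let $u$ be the gauge of Proposition \ref{gauges} ii). Choose a compactly supported $\zeta$ with values in $[0,1]$, equal to $1$ on $W$ and on the collar, such that $C(W,u)\int u^2|d\zeta|^2\le1$. By Proposition \ref{gradient}, $\int a|d\zeta|^2\le1$ for large $j$. Proposition \ref{hardy} with $\chi=\chi_0\zeta$ then gives $\int\zeta^2a^3\sigma^2\le C(X)$. Hence
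$$\sum_Q\vol(Q_0)=\int\zeta^2\omega+\int d(\zeta^2)\wedge\eta\le C\int\zeta^2a^3\sigma^2+C\int a|d\zeta|^2\le C(X).$$
Each hyperbolic piece contributes at least $v_0$ to the left side. \qed

\section{A tameness criterion}\label{sec4}

This section is purely topological.

\begin{theo}\label{criterion}
Let $M$ be an orientable $3$-manifold with finitely many ends and finitely generated fundamental group. Assume that, for every sufficiently large smooth compact domain $K$, the closure $X$ of each unbounded component of $M\setminus K$ satisfies the conclusions of Proposition \ref{rank} and Theorem \ref{volume}. Then $M$ is tame.
\end{theo}

We use freely the loop theorem \cite{Hem} and the Poincar\'e conjecture \cite{MT}.

\subsection{Full domains}
Choose a large connected compact domain $K_0$ such that $\pi_1(K_0)\to\pi_1(M)$ is onto and each component of $M\setminus K_0$ contains exactly one end of $M$. A closed connected surface in $M\setminus K_0$ has zero mod $2$ intersection with every loop, so it separates $M$.

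The side of a sphere of $M\setminus K_0$ that does not contain $K_0$ is simply connected. If this side is compact, it is a ball. Likewise, an end which is cut off by spheres outside every compact set has a neighborhood $\bS^2\times[0,\infty)$. We cap off these ends and enlarge $K_0$. We may then assume that every sphere in $M\setminus K_0$ bounds a ball in $M\setminus K_0$.

Call a connected compact domain $W$ \emph{full} if $K_0\subset\operatorname{int}W$ and $M\setminus W$ has no bounded component. Then $\partial W$ has one component for each end, and none of them is a sphere. The \emph{genus} of $W$ is the sum of their genera. If $W\subset\operatorname{int}W'$ are full, the \emph{layer} $\overline{W'\setminus W}$ has one component $P$ for each end. This component is irreducible, and $\partial P$ consists of one component $S$ of $\partial W$ and one component $S'$ of $\partial W'$.

We say that $W'$ is \emph{$W$-tight} if $\partial W'$ is incompressible in $\overline{M\setminus W}$. If $W$ is $K$-tight and $W'$ is $W$-tight, then $W'$ is $K$-tight, by van Kampen's theorem.

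If $W'$ is not $W$-tight, we compress its boundary in $M\setminus W$, keep the part containing $W$, and fill the bounded complementary components. The result is a full domain of smaller genus. Cutting along a disc passes to a free factor, so the kernel of $\pi_1(W)\to\pi_1(W')$ does not decrease in this process. Moreover $\pi_1(M)$ is finitely presented \cite{Sco}, so the kernel of $\pi_1(W)\to\pi_1(M)$ dies in some compact set. Consequently:
\begin{equation}\label{reduction}
\begin{gathered}\text{for every full }W\text{ there is a }W\text{-tight }W'\text{ such that}\\ \ker\big(\pi_1W\to\pi_1W'\big)=\ker\big(\pi_1W\to\pi_1M\big).\end{gathered}
\end{equation}

\subsection{Exhaustion by cores}

\begin{lemm}\label{torus}
Let $P$ be compact, orientable and irreducible, with incompressible boundary consisting of a torus $S$ and one other component $S'$. Assume that $P$ has no hyperbolic piece and that every torus in $\operatorname{int}P$ separates. If $W$ is a $3$-manifold having $S$ as a boundary component, then $\pi_1(W)\to\pi_1(W\cup_SP)$ is injective.
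\end{lemm}

\begin{proof}
This is clear if $S$ is incompressible in $W$. Otherwise let $m$ be the slope of a compressing disc, and $P(m)$ the Dehn filling. Then $\pi_1(W)=G*\Z$ and $\pi_1(W\cup P)=G*\pi_1(P(m))$, where $\Z$ is generated by the core of the filling. We prove that this core has infinite order in $P(m)$, by induction on the number of pieces.

The torus $S$ lies in a single Seifert piece $Y$. If $Y$ does not meet $S'$, some frontier torus $T$ of $Y$ separates $S$ from $S'$. The induction hypothesis then applies to the part $P'$ of $P$ between $T$ and $S'$.

Suppose first that $m$ is not the fiber. Then $Y(m)$ is a Seifert manifold with boundary, and its fibers, among them the core, have infinite order in it. If the frontier of $Y(m)$ is $\pi_1$-injective, we are done. Otherwise $Y(m)$ is a solid torus bounded by $T$. Then $P(m)$ is a filling of $P'$, and our core is a non zero power of the core of that filling.

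Suppose now that $m$ is the fiber. If $Y$ meets $S'$, a vertical annulus from $S$ to $S'$ extends to a proper disc in $P(m)$ meeting the core once. The core then has infinite order in homology. If $Y$ does not meet $S'$, a vertical annulus from $S$ to $T$ gives a disc meeting the core once, whose boundary is a fiber $m'\subset T$. Intersection with this disc defines a map from the part of $P(m)$ bounded by $T$ to a solid torus with meridian $m'$, equal to the identity on $T$. We obtain a map $P(m)\to P'(m')$ sending core to core.
\end{proof}

Call a full domain $V$ a \emph{core} if $\pi_1(V)\to\pi_1(M)$ is an isomorphism and no full domain containing $V$ has smaller genus.

\begin{prop}\label{cores}
For every full $K$ there is a $K$-tight core $V$ such that no layer between two $K$-tight domains containing $V$ has a hyperbolic piece.
\end{prop}

\begin{proof}
By Theorem \ref{volume}, the number of layers with a hyperbolic piece in a nested chain of $K$-tight domains is bounded. Let $W_*$ be the last term of a chain realizing the maximum. Then no layer between $K$-tight domains containing $W_*$ in their interior has a hyperbolic piece.

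Let $V$ have least genus among the full domains containing $W_*$ in their interior. It is $W_*$-tight, hence $K$-tight. We have to show that $N=\ker(\pi_1V\to\pi_1M)$ is trivial.

Apply \eqref{reduction} twice to obtain $V\subset W_1\subset W_2$. Then $N$ dies in $W_1$, and $\pi_1(V)$ and $\pi_1(W_1)$ have the same image in $\pi_1(W_2)$. The layer $\overline{W_2\setminus V}$ has no hyperbolic piece. Let $A$ be the union of $V$ and of those components of this layer whose inner boundary is a torus. By Lemma \ref{torus}, $\pi_1(V)\to\pi_1(A)$ is injective.

Let $P$ be another component of the layer, with inner boundary $S$ and outer boundary $S'$. No page has its whole $\partial I$-bundle in $S$. Indeed, adding such a page to $V$ would increase the Euler characteristic of the boundary without creating spheres, and filling in would give a full domain of smaller genus. So each page meeting $S$ is a product $F\times I$ running from $S$ to $S'$. The rest of $S$ consists of annuli.

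Let $A'$ be the union of $A$, of thin collars of these surfaces $S$, and of these product pages. It deformation retracts onto $A$. Its frontier in $W_2$ consists of annuli $\alpha_1,\dots,\alpha_k$, each $\pi_1$-injective in the layer.

These annuli define a map from $W_2$ to their dual graph. The map is trivial on $\pi_1(V)$, hence on $\pi_1(W_1)$. Let $\widehat W\to W_2$ be the covering induced by the universal cover of the graph. Then $W_1$ lifts homeomorphically to $\widehat W$. The lift meets exactly one copy of $V$. Being connected, it meets exactly one copy of $A$. We identify $A'$ with its copy containing that copy of $A$.

Each $\alpha_i$ separates $\widehat W$. From the side not containing $A'$, remove all the copies of $A$, and let $B_i$ be the remaining component that contains $\alpha_i$. Since $B_i$ projects into the layer, $\alpha_i$ is $\pi_1$-injective in $B_i$. The lift of $W_1$ lies in $A'\cup B_1\cup\dots\cup B_k$, so $N$ dies in this union.

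By the loop theorem, $\pi_1(\alpha_i)\to\pi_1(A')$ is injective or trivial. Attach the $B_i$ to $A'$ one at a time. In the first case we form an amalgamated product. In the second case, the new fundamental group retracts onto the previous one. So $\pi_1(A')$ injects at every stage. Hence $N$ dies in $A$, and $N$ is trivial.
\end{proof}

\subsection{Between two cores}
Fix a full $K$, and let $V_0$ be given by Proposition \ref{cores}. Applying the proposition to larger and larger domains, we obtain an exhaustion $V_0\subset V_1\subset\cdots$ of $M$ by cores.

For $i<j$, the domain $V_j$ is $V_i$-tight. Indeed, an outward compression would lower the genus. An inward compressing disc disjoint from $V_i$ would have to separate $V_j$ and cut off a simply connected part, because $\pi_1(V_i)\to\pi_1(V_j)$ is onto. The boundary of that part would consist of spheres, so the disc would be trivial. In particular all the $V_j$ are $K$-tight, and the layers between them have no hyperbolic piece.

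\begin{lemm}\label{layer}
Let $P$ be a component of $\overline{V_j\setminus V_i}$, with inner boundary $S$ and outer boundary $S'$. Then $S$ and $S'$ have the same genus, and $\pi_1(P)$ retracts onto $\pi_1(S)$. If this genus is at least two and $P$ contains no incompressible torus, then $P\simeq S\times I$.
\end{lemm}

\begin{proof}
By excision $H_1(P,S)=0$. Hence $\frac12(b_1(S)+b_1(S'))\le b_1(P)\le b_1(S)$. So the genus does not increase at any end, and since $V_i$ is a core it stays the same. If $S$ is a torus, $H_1(S)\to H_1(P)$ is thus an isomorphism, and abelianization gives the retraction.

Suppose that the genus is at least two. As in the previous proof, the pages meeting $S$ are products from $S$ to $S'$. They account for all of $\chi(S)=\chi(S')$, so there are no other pages. Therefore $P$ deformation retracts onto $S\cup B$, where $B$ is the union of the Seifert pieces, and $B\cap S$ consists of annuli.

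From $H_0(P,S)=H_1(P,S)=0$ we see that each component $B'$ of $B$ meets $S$ in exactly one annulus, whose core generates $H_1(B')$. As $b_1(B')\ge1$, we have $H_1(B')=\Z$. Abelianizing each $\pi_1(B')$ gives the retraction.

If $P$ contains no incompressible torus, each $B'$ is a solid torus. Then $\pi_1(S)\to\pi_1(P)$ is an isomorphism, and $P$ is a product by \cite[Theorem 10.2]{Hem}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Let $X$ be the closure of a component of $M\setminus V_0$. Put $P_n=X\cap V_n$, and let $S_n$ be its outer boundary. The genus $\mathfrak g$ of $S_n$ does not depend on $n$.

By Proposition \ref{rank}, $\pi_1(X)$ is generated by $\pi_1(X\setminus P_n)$ and $r$ elements. Since $\pi_1(X)$ is the increasing union of the $\pi_1(P_m)$, for large $m$ the group $\pi_1(P_n)$ lies in the subgroup of $\pi_1(P_m)$ generated by $\pi_1(\overline{P_m\setminus P_n})$ and $r$ elements. Lemma \ref{layer} gives a retraction $\pi_1(P_m)\to\pi_1(P_n)$ which sends $\pi_1(\overline{P_m\setminus P_n})$ onto $\pi_1(S_n)$. So $\pi_1(P_n)$ has rank at most $2\mathfrak g+r$.

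The double $DP_n$ is closed and irreducible, and the rank of its fundamental group is at most $4\mathfrak g+2r+1$. By Proposition \ref{tori}, the number of disjoint, pairwise non parallel, incompressible tori in $DP_n$ is bounded independently of $n$.

Recall that a closed incompressible surface in $T^2\times I$ is a torus parallel to the boundary \cite{Wal}. If $\mathfrak g\ge2$, each layer $\overline{P_{i+1}\setminus P_i}$ which is not a product contains an incompressible torus, and tori from different layers are not parallel. If $\mathfrak g=1$, two of the tori $S_i$ are parallel in $DP_n$ only when all the layers between them are products. In both cases, all but finitely many layers are products. Hence $M$ is tame.
\end{proof}

\section{Proof of the theorems}\label{sec5}

\subsection{Tameness}
Under the hypotheses of Theorem \ref{A}, Proposition \ref{rank} and Theorem \ref{volume} apply outside every large compact domain. Proposition \ref{rank} also shows that $M$ has finitely many ends. Theorem \ref{A} follows from Theorem \ref{criterion}.

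\subsection{Coverings with two ends}
The next statement is due to Sun--Wang--Zhu \cite{SWZ} and Mannella--Pozzetta \cite{MP}. For completeness we give the Busemann function proof, which is the one in \cite{SWZ}.

\begin{prop}\label{split}
Let $(M^3,g)$ be complete with at least two ends, and let $u>0$ solve $Lu=0$. Then $(M,g)=(\R\times\Sigma,dt^2+f(t)^2g_\Sigma)$ with $\Sigma$ closed, and $uf$ is constant.
\end{prop}

\begin{proof}
Write the complement of a compact set as a disjoint union of two unbounded open sets. Take $\cL$-shortest paths between their parts outside larger and larger balls. A subsequence converges to a $\bd$-minimizing path $\gamma\colon\R\to M$, parametrized by $g$-arclength. Put
$$b_\pm=\lim_{t\to\pm\infty}\big(\bd(\cdot,\gamma(t))-\bd(\gamma(0),\gamma(t))\big).$$
For $x$ in a compact domain $\Omega$, the value $b_\pm(x)$ is the minimum of $\cL(c)+b_\pm(\text{end of }c)$ over the paths in $\Omega$ from $x$ to $\partial\Omega$. The proof of Corollary \ref{super} shows that $b_\pm$ are superharmonic. Their sum is non negative and vanishes on $\gamma$. So $b=b_+=-b_-$ is harmonic, and $|db|=u^2$.

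Formula \eqref{bochner} for $b$, together with $Lu=0$, forces $\delta=0$. By \eqref{dn}, the field $n=\nabla b/|db|$ is geodesic, $u$ is locally constant on the level sets of $b$, and these are umbilic with principal curvatures $-\partial_n\log u$. If $\Sigma$ is a component of a level set, the flow of $n$ is therefore a local isometry from a complete warped product $\R\times\Sigma$ to $M$, with $uf$ constant. It is a covering. It is injective, because $b$ pulls back to an increasing function of $t$. As $M$ has at least two ends, $\Sigma$ is compact.
\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem \ref{B}]
Let $u>0$ solve $Lu=0$ on $M$ \cite{FS}. By lifting $u$, we see that $L\ge0$ on every covering of $M$.

Suppose first that some covering has at least two ends. By Proposition \ref{split}, the universal cover is a warped product $\R\times\wt\Sigma$ with $\Sigma$ closed, and $u$ depends only on $t$. We check that $\pi_1(M)$ permutes the slices.

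If $u$ is not constant, a slice on which $du\ne0$ is mapped to a slice, since $u$ is invariant. All the slices are equidistant from it, so they are permuted. If $u$ is constant, the metric is a product with $\Ricci\ge0$, and $\wt\Sigma$ is a sphere or a flat plane. In the first case every isometry preserves the splitting. In the second, $\pi_1(M)$ is not cocompact and contains a lattice of horizontal translations. This lattice has finite index by Bieberbach's theorem, so the horizontal direction is preserved.

Thus $\pi_1(M)$ acts isometrically on $\R$, and the kernel of this action is cocompact on the slices. Since $M$ is open, the image contains no non trivial translation, so it has order at most two. This is case i).

Suppose now that every covering has one end, and let $M'$ be a covering with finitely generated fundamental group. By Theorem \ref{A}, $M'$ is the interior of a compact manifold $N$, whose boundary is connected. In the covering of $N$ associated with the image of $\pi_1(\partial N)$, one boundary component is a compact surface covering $\partial N$ with degree one. The interior of this covering has one end, so the covering is compact and has no other boundary component. It therefore has degree one, and $\pi_1(\partial N)\to\pi_1(N)$ is onto. It is a classical consequence of the loop theorem and the Poincar\'e conjecture that $N$ is then a handlebody. This is case ii).
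\end{proof}

\begin{proof}[Proof of Corollaries \ref{C} and \ref{D}]
The interior of a handlebody is the product of a planar surface with $\R$, so the condition in Corollary \ref{C} is necessary. A contractible manifold cannot be in case i) of Theorem \ref{B}, so it is $\R^3$. If $\Ricci\ge-2g$, then $L\ge\Delta-1$, and the restrictions in Corollary \ref{D} follow from Theorems \ref{A} and \ref{B}.

Conversely, every surface $\Sigma$ has a complete metric of curvature at least $-1$. On any line bundle over $\Sigma$, the metric $dt^2+\cosh^2t\;g_\Sigma$ is well defined, complete, and has sectional curvature at least $-1$. The function $u=1/\cosh t$ satisfies $\Delta u=u$. Hence $\lambda_0=1$ and $L\ge0$.
\end{proof}

\appendix
\section{Two auxiliary results}

\begin{prop}\label{gauges}
Let $X$ be as in Section \ref{sec2}.
\begin{enumerate}[i)]
\item There is a gauge with $Lu>0$ on $X$.
\item There is a gauge $u$ such that, for every compact $A\subset X$ and every $\ve>0$, some compactly supported Lipschitz function $\zeta\colon X\to[0,1]$ equals $1$ on $A$ and satisfies $\int u^2|d\zeta|^2<\ve$.
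\end{enumerate}
\end{prop}

\begin{proof}
By \cite{FS}, there is a positive solution of $Lu_0=0$ on a neighborhood of $X$. It is $C^{2,\alpha}_{loc}$ because $\Ric$ is locally Lipschitz. The operator $\Delta_0v=u_0^{-1}L(u_0v)$ is the Laplacian with weight $u_0^2$.

On a slightly larger manifold with boundary, $\Delta_0$ has a positive Dirichlet Green kernel. Applying it to a smooth positive function which decays fast enough gives $v>0$ with $\Delta_0v>0$. Then $u=u_0v$ satisfies i).

For ii), let $v_j$ solve $\Delta_0v_j=0$ in $\Omega_j$, with $v_j=1$ on $\partial X$ and $v_j=0$ on and beyond $\partial_+\Omega_j$. Put $v=\lim v_j>0$ and $u=u_0v$. The functions $v_j/v$ are harmonic in $\Omega_j$ for the weight $u^2$, and they tend to $1$ in $C^1_{loc}(X)$. Their energies equal their fluxes through $\partial X$, which tend to zero. Take $\zeta=\min(1,2v_j/v)$ with $j$ large.
\end{proof}

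\begin{prop}\label{tori}
Let $N$ be a closed orientable irreducible $3$-manifold whose fundamental group is generated by $r$ elements. The number of disjoint, pairwise non parallel, incompressible tori in $N$ is bounded in terms of $r$.
\end{prop}

\begin{proof}
If $N$ is finitely covered by a torus bundle, $\pi_1(N)$ is virtually solvable, and any two disjoint incompressible tori are parallel. Otherwise, the action of $\pi_1(N)$ on the tree of its torus decomposition is $4$-acylindrical \cite[Lemma 2.4]{WZ}. By Weidmann's theorem \cite{Wei}, a minimal $k$-acylindrical splitting of a non cyclic, freely indecomposable group of rank $r$ has at most $1+2k(r-1)$ vertices. The graph of the decomposition has first Betti number at most $r$. So the numbers of pieces and of cutting tori are bounded.

Given a Seifert piece, kill its fiber and everything outside it. This maps $\pi_1(N)$ onto the group of the closed orbifold $O$ obtained by capping the base with discs. If $\chi(O)<0$, an orientable surface subgroup of index $d$ has rank $2-d\chi(O)\le d(r-1)+1$, so $-\chi(O)\le r$. This bounds the genus and the number of cone points of the base.

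A family of disjoint incompressible tori can be isotoped so that each is parallel to a cutting torus or vertical in a Seifert piece. Non parallel vertical tori correspond to non parallel curves in the bases, and the bound follows.
\end{proof}

\end{document}
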